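\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Khr}{\widetilde{Kh}}
\newcommand{\sh}[1]{\langle #1\rangle}
\newcommand{\vt}{\vartheta}

\title[The concordance invariants are independent]{The Ozsv\'ath-Szab\'o and Rasmussen concordance invariants are independent in all characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Ozsv\'ath-Szab\'o invariant $\tau$ and the Rasmussen invariants $s_c$, one for each characteristic $c$, are linearly independent. They are separated by twisted Whitehead doubles of the $(n,n+1)$ torus knots. We also determine exactly which values these invariants take simultaneously on knots of bounded genus.
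\end{abstract}
\maketitle

\section{Introduction}

Ozsv\'ath and Szab\'o \cite{OS} extracted a concordance invariant $\tau$ from knot Floer homology, and Rasmussen \cite{Ras} extracted a similar invariant $s$ from Khovanov homology. Rasmussen's construction works over any field \cite{MTV,LS}. The result depends only on the characteristic $c$, and we denote it by $s_c$. Each of $\tau,s_0/2,s_2/2,s_3/2,\dots$ is a homomorphism from the smooth concordance group to $\Z$ which is at most the slice genus $g_4$, with equality for positive torus knots. The following is known about the relations among them, where $D_+(K,t)$ denotes the $t$-twisted positive Whitehead double of $K$.

\begin{enumerate}
\item $s_0\ne2\tau$. Hedden and Ording \cite{HO} proved this using $D_+(T_{2,3},2)$, and Livingston \cite{Liv} found a topologically slice example.
\item $s_p\neq s_0$ for a few small primes $p$, by computer calculation. This is due to Seed for $p=2$ (see \cite{LS}) and to Lewark and Zibrowius for $p=3$. See \cite{LZ,Sch}.
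\item On any given knot, $s_p=s_0$ for all but finitely many primes $p$ \cite{Sch}.
\item The pair $(\tau,s_2/2)$ takes every value in $\{-g,\dots,g\}^2$ on knots of genus $g$ and Alexander polynomial one \cite{LZ}.
\end{enumerate}

\noindent Lipshitz and Sarkar \cite[Question 6.2]{LS} asked for the image of the homomorphism formed by all the $s_c$, and the following was proposed.

\bigskip
\noindent{\bf Conjecture} ({\em Sch\"utz} \cite[Conjecture 1.3]{Sch}). The homomorphism $\big((s_0-s_p)/2\big)_p$ from the concordance group to $\bigoplus_{p\text{ prime}}\Z$ is surjective.
\bigskip

Small examples suggested that doubles of $T_{p,p+1}$ should distinguish $s_p$ from $s_0$ \cite{LZ,Sch}. We prove that they do. For a nonzero integer $n$, put
$$f_c(n)=\begin{cases}n^2&\text{if $c$ is a prime dividing $n$,}\\ n^2-1&\text{otherwise.}\end{cases}$$

\begin{theorem}\label{thm:torus}
Let $n\ge2$. Then $s_c(D_+(T_{n,n+1},t))$ equals $2$ for $t<f_c(n)$ and $0$ for $t\ge f_c(n)$. In particular, for a prime $p$ the knot $D_+(T_{p,p+1},p^2-1)$ has $s_p=2$, while $\tau$ and every other $s_c$ vanish on it.
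\end{theorem}

The value of $\tau$ here comes from Hedden's formula, recalled below. The case $n=t=2$ is the example of Hedden and Ording. Together with the trefoil, these knots show that $\tau,s_0,s_2,s_3,s_5,\dots$ are linearly independent, and they prove the conjecture. In fact the genus bound and (3) are the only constraints on these invariants.

\begin{theorem}\label{thm:geo}
Let $g\ge0$ and $a_\tau,a_0,a_2,a_3,a_5,\dots$ be integers. There is a knot $K$ with
$$g_4(K)\le g,\qquad \tau(K)=a_\tau,\qquad s_c(K)=2a_c\ \text{ for all }c$$
if and only if all $|a_i|\le g$ and $a_p=a_0$ for all but finitely many primes $p$. In that case $K$ can be chosen with Seifert genus at most $g$ and Alexander polynomial one, and hence topologically slice \cite{FQ}.
\end{theorem}

Let $\nu$ be $\tau$ or $s_c/2$. Livingston and Naik \cite{LN} showed that there is an integer $\vt_\nu(K)$ such that $\nu(D_+(K,t))$ is $1$ for $t<\vt_\nu(K)$ and $0$ otherwise. They also bounded it, independently of $\nu$, by Thurston-Bennequin numbers. We follow the notation of \cite{LZ} and write $\vt_c$ for $\vt_{s_c/2}$; the invariant $t_\nu$ of \cite{LN,HO} is $\vt_\nu-1$. Hedden \cite{He} proved that $\vt_\tau=2\tau$. Theorem \ref{thm:torus} says that $\vt_c(T_{n,n+1})=f_c(n)$. To prove Theorem \ref{thm:geo} we find the growth of $\vt_c$ under twisting.

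\begin{theorem}\label{thm:twist}
Let $K_k$ be obtained from a knot $K$ by $k\ge0$ right-handed full twists along a disk which has algebraic intersection number $n\ne0$ with $K$. There is a constant $C$, independent of $k$ and $c$, such that
$$|\vt_c(K_k)-kf_c(n)|\le C.$$
\end{theorem}

For example, $\vt_0(T_{2,2k+1})=3k+O(1)$. Hedden and Ording guessed the exact value $3k$. We confirm this only up to a bounded error, since we do not compute $C$.

The proofs use no computer calculation. We first show that $\vt_c(K)$ is the framing at which the Khovanov class of an annulus along $K$ becomes nonzero. We then express these classes as divided powers $\omega^{(j)}$ in a Hochschild homology group. A natural operator sends $\omega^{(j)}$ to $n\omega^{(j-1)}$, and this factor $n$ is the source of the dependence on $c$. The link between full twists and Hochschild homology of arc algebras is due to Rozansky \cite{Roz}, and was developed in \cite{Wil,MMSW}. Theorem \ref{thm:torus} also uses Ren's results on $T_{M,M}$ \cite{Ren} and an induction in the manner of Sto\v si\'c \cite{Sto}.

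\section{Computation}

\subsection{Computation of $s$ for a Whitehead double}

Fix a field $\F$ of characteristic $c$. We write bidegrees as $(h,q)$, and $\sh{h,q}$ raises the bidegree by $(h,q)$. We use Bar-Natan's local formalism \cite{BN} with the Frobenius algebra $\F[H][x]/(x^2-Hx)$, where $x$ and $H$ have $q$-degree $-2$. Recall two rules. A saddle followed by its reverse acts as $x'+x''-H$, where $x',x''$ are the dots on the two arcs involved. Sliding a dot through a crossing replaces $x$ by $H-x$, up to homotopy.

Let $BN$ denote reduced homology, in which the dot at a basepoint is set to zero. For the unknot $U$, we have $BN(U)=\F[H]$, generated in bidegree $(0,0)$. For a knot $K$ the module $BN(K)$ has rank one, and $s_c(K)$ is the largest $q$-degree of a non-torsion class \cite[Section 3]{KWZ}. Setting $H=0$ in the complex gives reduced Khovanov homology $\Khr$.

Let $L(K,t)$ be the oriented boundary of the annulus with core $K$ and framing $t$. We draw it by doubling a diagram of $K$ and inserting full twists, so that each edge passes through an even number of crossings. Cutting the annulus is a saddle to the unknot. This saddle and its reverse induce maps of $q$-degree $-1$,
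$$\kappa:BN(L(K,t))\to BN(U),\qquad \kappa^*:BN(U)\to BN(L(K,t)).$$
Put the basepoint on one edge next to the cut, and let $x$ be the dot on the other edge. The two rules give
\begin{equation}\label{eq:saddles}
\kappa^*\kappa=x-H,\qquad \kappa\kappa^*=-H,\qquad x\kappa^*=0.
\end{equation}
The \emph{annulus class} $\alpha(K,t)\in\Khr^{0,-1}(L(K,t))$ is the reduction of $\kappa^*(1)$ modulo $H$.

\begin{prop}\label{prop:criterion}
$\alpha(K,t)=0$ if and only if $t<\vt_c(K)$.
\end{prop}

\begin{proof}
Put $L=L(K,t)$ and place the clasp at the cut. The usual simplification of a two-crossing twist region shows that the reduced complex of $D_+(K,t)$ is equivalent to the total complex of
$$C(L)\sh{0,1}\xrightarrow{\ x\ }C(L)\sh{1,3}\xrightarrow{\ \kappa\ }C(U)\sh{2,4}.$$
Let $p$ be the map on homology given by projection to the first term. Since $BN^{-1}(U)=0$, a class $z\in BN^0(L)$ lies in the image of $p$ exactly when $xz=0$. By \eqref{eq:saddles}, $\kappa^*(1)$ is such a class and $\kappa p\ne0$. As $BN(D_+(K,t))$ has rank one, $\kappa p$ is nonzero exactly on the non-torsion classes. Hence $s_c(D_+(K,t))=2$ if and only if there is $z\in BN^{0,1}(L)$ with $xz=0$ and $\kappa z=1$.

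For such a class, \eqref{eq:saddles} gives $\kappa^*(1)=-Hz$. Conversely, suppose that $\kappa^*(1)=-Hz$. Applying $\kappa$ gives $\kappa z=1$, and then $xz=Hz+\kappa^*(1)=0$. Finally, $\kappa^*(1)$ is divisible by $H$ exactly when $\alpha(K,t)=0$.
\end{proof}

From now on we set $H=0$ unless we say otherwise. Let $1$ and $e$ be the two crossingless $(2,2)$ tangles. Let $G=[1\sh{-1,-2}\to e\sh{0,-1}]$ be the right-handed half twist, graded as a crossing of oppositely oriented strands. Then $eG\simeq e$.

\begin{lemma}\label{lem:mirror}
$\vt_c(K)+\vt_c(-K)\ge0$, where $-K$ is the concordance inverse.
\end{lemma}

\begin{proof}
Let $t=-\vt_c(-K)$, so that $\alpha(-K,-t)\ne0$. Mirroring dualizes the complexes and exchanges $\kappa$ with $\kappa^*$. So there is $z\in\Khr(L(K,t))$ with $\kappa z=1$, and $\alpha(K,t)=xz$ by \eqref{eq:saddles}. Next to the cut, place one full twist
$$G^2\simeq[\,1\sh{-2,-4}\to e\sh{-1,-3}\to e\sh{0,-1}\,].$$
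The first map is a saddle and the second is a difference of dots. The saddle out of the last term defines a chain map $\lambda:G^2\to1$. After capping off and delooping, $\lambda$ becomes a homotopy equivalence, so it sends $\alpha(K,t)$ to a unit multiple of $\alpha(K,t-1)$. Also $x\lambda=0$, because the saddle connects the two edges. Thus $\alpha(K,t-1)=0$, which means $t\le\vt_c(K)$.
\end{proof}

We need one known inequality. A right-handed full twist along a disk meeting a knot algebraically zero times does not increase $s_c$; see \cite{MMSW}, and \cite[Corollary 1.4]{Ren} for arbitrary fields. With $K_k$ as in Theorem \ref{thm:twist}, $k$ such twists turn $D_+(K,t)$ into $D_+(K_k,t+kn^2)$. Therefore
\begin{equation}\label{eq:adj}
\vt_c(K_k)\le\vt_c(K)+kn^2.
\end{equation}

\subsection{Computation of the annulus class}

Fix $m\ge1$. We consider tangles with $2m$ endpoints at the top and $2m$ at the bottom, as objects of Bar-Natan's homotopy category. In a product $WW'$ the factor $W$ is on top, and $\widehat W$ is the closure of $W$. The tangles $G$ and $e$ act on the two leftmost strands. Let $F=F_m$ be the right-handed full twist, graded using an orientation with $m$ strands in each direction. Its identity resolution has bidegree
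$$\mathbf d_m=(-2m^2,\,-2m(m+1)).$$
If $v$ consists of $m-l$ cups and $2l$ through strands, and $\bar v$ is its reflection, then isotopies give
\begin{equation}\label{eq:slide}
Fv\simeq vF_l,\qquad \bar vF\simeq F_l\bar v,
\end{equation}
with no shift in bidegree.

Following Khovanov \cite{Kh}, put $[W]=\bigoplus_{v,v'}CKh(\bar vWv')\sh{0,-m}$, where $CKh$ is the unreduced complex and $v,v'$ run over crossingless matchings. Then $\Lambda=[1]$ is the arc algebra, with idempotents $1_v$. Each $[W]$ is a complex of $\Lambda$-bimodules which are projective on either side, and $[WW']=[W]\otimes_\Lambda[W']$.

Let $x_*$ be the dot at the top left endpoint, which is our basepoint. Let $a$ be the matching that pairs the points $2i-1$ and $2i$ for each $i$. We call these pairs \emph{bands}, and put
$$B=1_a\Lambda1_a=\F[x_1,\dots,x_m]/(x_i^2).$$
Counting Hochschild degree negatively in $h$, define
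\begin{gather*}
\cB(W)=HH(B;1_ax_*[W]1_a)\sh{0,1},\qquad \cH(W)=HH(\Lambda;x_*[W])\sh{0,1},\\ \cC(W)=\Khr(\widehat W).
\end{gather*}
These functors take exact triangles to long exact sequences. There are natural maps
$$\cB\xrightarrow{\ \phi\ }\cH\xrightarrow{\ \psi\ }\cC,\qquad b=\psi\phi.$$
The map $\phi$ comes from $B\subset\Lambda$. The map $\psi$ projects to Hochschild degree zero and joins $\bar v$ to $v$ by $m$ saddles, turning $\bar vWv$ into $\widehat W$. Omitting $x_*$ and the shift gives unreduced versions $\cB_+,\cC_+$, again with a map $b$. Inclusion of subcomplexes gives maps $\iota$ of bidegree $(0,-1)$ from the reduced to the unreduced groups. All of this is defined over $\Z$.

We compute $HH(B;\,\cdot\,)$ with Tate's resolution \cite[Theorem 4]{Tate}. Write $x_i,x_i'$ for the left and right actions, and choose signs $\varepsilon_i$ with $\varepsilon_1=1$. The resolution of $B$ is obtained from $B\otimes B$ by adjoining exterior variables $\xi_i$ of bidegree $(-1,-2)$ and divided power variables $\gamma_i$ of bidegree $(-2,-4)$, with
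$$d\xi_i=\varepsilon_i(x_i-x_i'),\qquad d\gamma_i=(x_i+x_i')\xi_i.$$
The derivation $\partial=\sum_i\varepsilon_i\,\partial/\partial\gamma_i$ commutes with $d$, so it acts naturally on $\cB$ and $\cB_+$.

By \eqref{eq:slide}, the homology of $1_a[F]$ is $1_a\Lambda$, concentrated in one homological degree. The left action of $B$ on it is the usual one, because each strand of $F$ passes through an even number of crossings. So the two are isomorphic in the derived category of bimodules. This gives isomorphisms
\begin{equation}\label{eq:BF}
\cB(FW)\cong\cB(W),\qquad\cB_+(FW)\cong\cB_+(W),
\end{equation}
natural in $W$ and compatible with $\partial$ and $\iota$.

Now let a knot $K$ be the closure of an $(m,m)$ tangle. Let $V$ be the double of this tangle, with full twists inserted so that $\widehat V=L(K,t)$. Number the bands in the order in which $K$ visits them, starting with the leftmost, and orient $K$ upward there. Let $\varepsilon_i=1$ if $K$ runs upward through the $i$th band and $\varepsilon_i=-1$ otherwise, and put $n=\sum\varepsilon_i$. Then $F^kV$ is a tangle of the same kind, with closure $L(K_k,t+kn^2)$. Define
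$$\omega=\sum_i\gamma_i+\sum_{i<i'}\xi_i\xi_{i'},$$
and let $\omega^{(j)}$ be its $j$th divided power.

\begin{prop}\label{prop:omega}
For $j\ge0$, the space $\cB^{-2j,*}(V)$ is one-dimensional, spanned by the class of $\omega^{(j)}$ in bidegree $(-2j,-4j-1)$. We have $\partial\omega^{(j)}=n\omega^{(j-1)}$ for $j\geq1$, and
$$b(\omega^{(j)})=0\quad\Longleftrightarrow\quad t-j<\vt_c(K).$$
\end{prop}

\begin{proof}
The link $\bar aVa$ is an $m$-component unlink, bounding the pieces into which the annulus has been cut. Its homology lies in degree $h=0$, so we may replace the complex by its homology. The reduced homology is
$$N=\F[z_1,\dots,z_{m-1}]/(z_i^2),$$
with $1$ in bidegree $(0,-1)$. Here $z_i$ is the dot on the piece running from the $i$th band to the next. We put $z_0=z_m=0$ for the piece containing the basepoint. Each edge of a piece passes through an even number of crossings. Hence $(x_i,x_i')$ acts as $(z_{i-1},z_i)$ if $\varepsilon_i=1$, and as $(z_i,z_{i-1})$ otherwise. So $\cB(V)$ is the homology of $N\langle\xi_i,\gamma_i\rangle$, with
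$$d\xi_i=z_{i-1}-z_i,\qquad d\gamma_i=(z_{i-1}+z_i)\xi_i.$$
The telescoping sum
$$d\sum_{i<i'}\xi_i\xi_{i'}=\sum_i(z_0+z_m-z_{i-1}-z_i)\xi_i$$
shows that $d\omega=0$. Clearly $\partial\omega=n$.

The variables $z_1,\xi_1,\gamma_1$ generate the standard resolution of $\F$ over $\F[z_1]/(z_1^2)$, so setting them to zero is a quasi-isomorphism. Repeating this for $i=2,\dots,m-1$ leaves $\F\langle\xi_m,\gamma_m\rangle$ with zero differential, and takes $\omega^{(j)}$ to $\gamma_m^{(j)}$. This proves the first two assertions.

For $j=0$, the map $b$ applies $m$ saddles to the top generator of the homology of the unlink. The first $m-1$ saddles merge the unlink into an unknot, and the last is $\kappa^*$. The merges send the top generator to a generator. Indeed, over $\F[H]$ the top generator has a nonzero coefficient on each canonical (Lee) generator, and exactly one of these survives. Its image is therefore a non-torsion class of $q$-degree zero. So $b(1)$ is a unit multiple of $\alpha(K,t)$, and Proposition \ref{prop:criterion} applies.

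For $j\ge1$, consider the exact triangles
$$eV\sh{0,-1}\longrightarrow G^rV\longrightarrow G^{r-1}V\sh{-1,-2},\qquad r\in\Z.$$
The group $\cC(eV)$ lies in degree $h=0$, since the closure is an unknot. So does $\cB(eV)$. In this case the basepoint lies on a separate small circle, so the calculation above applies with $z_m$ a free variable, and all $m$ triples cancel. It follows that the composite $V\to G^{-2}V\sh{-2,-4}$ is injective on both $\cB$ and $\cC$ in degree $h=-2j$. It therefore sends $\omega^{(j)}$ to a nonzero multiple of the class $\omega^{(j-1)}$ for the framing $t-1$. The images of these two classes under $b$ vanish together, and induction on $j$ finishes the proof.
\end{proof}

\subsection{Twisted Whitehead doubles of $(n,n+1)$ torus knots}

Let $M$ be even, and let $\rho=\sigma_1\cdots\sigma_{M-1}$ be the braid on $M$ strands. Consider the unreduced complex of the closure of a word in the $\sigma_i$ and the turnbacks $e_i$. We grade it by the number $h$ of letters $\sigma_i$ resolved to $e_i$, and by the weight
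$$w=M+\#\{\text{circles labeled }1\}-\#\{\text{circles labeled }x\}.$$
Up to a constant, $q=h+w$. Put $\beta_M(w)=-\infty$ for $w<0$, and for $r\geq0$ put
$$\beta_M(2r)=2r(M-r),\qquad\beta_M(2r+1)=2r(M-r)+1.$$
In these gradings, \cite[Theorem 2.1(1) and Corollary 2.2]{Ren} and the universal coefficient theorem give the following.

\begin{theorem}[Ren]\label{thm:ren}
For $w\le M-2$, the homology of $T_{M,M}=\widehat{\rho^M}$ over $\Z$ or $\F$ vanishes when $h>\beta_M(w)$. For $0\le r\le M/2$, the integral group with $(h,w)=(2r(M-r),2r)$ is $\Z$. For $r\ge1$, the saddle $T_{M-2,M-2}\sqcup U\to T_{M,M}$ sends the generator for $(M-2,r-1)$, tensored with $x$, to the generator for $(M,r)$.
\end{theorem}

For $0\le j\le2M-2$, let $D_j$ be the complex of the closure of $\rho^M$ followed by the first $j$ letters of $\rho^2$. For $j\geq1$, let $E_j\subset D_j$ be the subcomplex in which the last letter $\sigma_i$ is resolved to $e_i$. Then $D_j/E_j=D_{j-1}$.

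\begin{lemma}\label{lem:stosic}
Let $w\le M-2$. The homologies of $D_j$ and $E_j$ vanish when $h>\beta_M(w)$. If $w$ is even, that of $E_j$ also vanishes when $h=\beta_M(w)$.
\end{lemma}

\begin{proof}
We induct on $M$. By Theorem \ref{thm:ren} and the long exact sequences, it suffices at each stage to treat the $E_j$. For $M=2$ they are unknots with homology in weights at least $3$.

Let $M\ge4$, and let primes refer to $M-2$ strands. Write $e_i=\cup_i\cap_i$. Reidemeister moves give the following equivalences, with the indicated shifts in $(h,w)$:
\begin{align*}
\cap_i\sigma_i&\simeq\cap_i&&(1,1),&\cap_i\sigma_{i\pm1}\cup_i&\simeq1&&(0,-1),\\
\cap_i\sigma_{i-1}\sigma_i&\simeq\cap_{i-1}&&(1,0),&\cap_i\rho^M&\simeq\rho'^{\,M-2}\cap_i&&(2M-2,2).
\end{align*}
Passing to $M-2$ strands contributes a further shift $(0,2)$, and the resolved letter contributes $(1,0)$. So if $E_j$ comes from the word $\rho^MYe_i$, it is equivalent to the closure of $\rho'^{\,M-2}\cap_iY\cup_i$, shifted by $(2M-1,4)$. Using $\cap_i\rho\simeq\rho'\cap_{i-1}$ for $i\ge2$, we find:
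$$
\begin{array}{l|l|l}
Ye_i&\cap_iY\cup_i&E_j\\ \hline
e_1&1\sqcup\text{circle}&D'(2M-1,3)\oplus D'(2M-1,5)\\
\sigma_1\cdots\sigma_{i-1}e_i,\ i\ge2&\sigma_1\cdots\sigma_{i-2}&D'(2M-1,3)\\
\rho e_1&\rho'&D'(2M,4)\\
\rho\sigma_1e_2&\rho'&D'(2M+1,5)\\
\rho\sigma_1\cdots\sigma_{i-1}e_i,\ i\ge3&\rho'\sigma_1\cdots\sigma_{i-3}e_{i-2}&E'(2M,4)
\end{array}
$$
Here $D'$ and $E'$ stand for one of the complexes $D_{j'}$ and $E_{j'}$ on $M-2$ strands, followed by its shift.

Let $w=2r$ or $2r+1$, with $r\le M/2-1$. If $w=2r+1$ and the shift is $(2M-1,3)$, the inductive hypothesis gives
$$h\le2(r-1)(M-1-r)+2M-1=\beta_M(w).$$
In every other case the weight on $M-2$ strands is at most $2r-3$, and
$$h\le2(r-2)(M-r)+1+(2M+1)=\beta_M(2r)-2M+4r+2\le\beta_M(2r)-2.\qedhere$$
\end{proof}

Now take $m=n$ and all $\varepsilon_i=1$. By \eqref{eq:BF}, $\cB_+(F)\cong HH(B;B)$. Put $X=x_1\cdots x_n$. The chains of bidegree $(-2,-2n-4)$ in $B\langle\xi_i,\gamma_i\rangle$ are spanned by the cycles $X\gamma_i$ and $X\xi_i\xi_{i'}$.

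\begin{lemma}\label{lem:corner}
For $\zeta\in\cB_+^{-2,-2n-4}(F)$, we have $b(\zeta)=0$ if and only if $\partial\zeta=0$.
\end{lemma}

\begin{proof}
We first work over $\Z$. The target $\cC_+^{-2,-2n-4}(F)$ is the infinite cyclic group of Theorem \ref{thm:ren} with $M=2n$ and $r=n-1$. Since $2X\xi_i\xi_{i'}=d((X/x_i)\gamma_i\xi_{i'})$, we have $b(X\xi_i\xi_{i'})=0$.

Let $I$ be a set of bands, and let $v$ have a cup on each band not in $I$. A cycle involving only the $\xi_i,\gamma_i$ with $i\in I$ is also a cycle for the tangle $\bar vFv$. By \eqref{eq:slide}, this tangle is $F_{|I|}$ together with $n-|I|$ circles. On such cycles, $b$ is the map $b$ for $\bar vFv$ followed by $n-|I|$ saddles.

Take $I=\{i\}$. For the Hopf link $\widehat F_1$, the class $b(x\gamma)$ is nonzero over every field. This follows from Proposition \ref{prop:omega} with $K=U$ and $t=j=1$, since $\iota$ is injective in the lowest homological degree of a complex. So $b(x\gamma)$ is a generator. Applying Theorem \ref{thm:ren} $n-1$ times shows that $b(X\gamma_i)$ is a generator.

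It remains to compare signs. Taking $|I|=2$, it suffices to prove that
\begin{equation}\label{eq:rel}
b\big(x_1x_2(\gamma_1-\gamma_2-\xi_1\xi_2)\big)=0\quad\text{in }\cC_+(F_2).
\end{equation}
Let $v_0$ be the nested matching of four points, and let $\Theta=v_0\bar v_0$. Then $1_a[\Theta]1_a=\Z[z,z']/(z^2,z'^2)$, where both $x_i$ act as $z$ and both $x_i'$ act as $z'$. Here
$$d(\gamma_1-\gamma_2-\xi_1\xi_2)=2z(\xi_1-\xi_2),$$
so $z(\gamma_1-\gamma_2-\xi_1\xi_2)$ is a cycle. The two saddles $\Theta\to1$ send $z$ to $x_1x_2$. Thus, by \eqref{eq:BF}, the left side of \eqref{eq:rel} comes from a class of degree $h=-2$ in $\cC_+(F_2\Theta)$. But $F_2\Theta\simeq\Theta$ is crossingless, so this class is zero.

Hence all the $b(X\gamma_i)$ equal the same generator, and this generator remains nonzero over $\F$. For $\zeta=\sum d_iX\gamma_i+\sum d_{ii'}X\xi_i\xi_{i'}$, both $b(\zeta)$ and $\partial\zeta=(\sum d_i)X$ therefore vanish exactly when $\sum d_i=0$.
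\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torus}]
Let $M=2n$ and $V=\rho^2$. This is the double of the $n$-braid $\sigma_1\cdots\sigma_{n-1}$ with one extra full twist. So $\widehat V=L(U,n)$ and $\widehat{FV}=L(T_{n,n+1},n^2+n)$. The tangle $V$ has $2n$ negative and $2n-2$ positive crossings. Projection to its identity resolution is therefore a chain map
$$\pi:V\to1\sh{-2n,-2n-2}.$$
By \eqref{eq:adj} and Proposition \ref{prop:omega}, it suffices to show that in $\cC(FV)$ we have $b(\omega^{(n+2)})=0$, and that $b(\omega^{(n+1)})=0$ exactly when $n=0$ in $\F$.

The unreduced complex of $\widehat{FV}$ is $D_{2M-2}$. Grade the reduced complex as a subcomplex of it. Then $b(\omega^{(n+1)})$ lies in degree $(h_0,w_0)=(2n^2-2,2n-2)$, and $b(\omega^{(n+2)})$ lies in degree $(h_0-2,w_0-2)$. We have $h_0=\beta_M(w_0)$, and $h_0-l>\beta_M(w_0-l)$ for all $l\ge1$. By Lemma \ref{lem:stosic}, the unreduced homology vanishes in the degrees $(h_0-l,w_0-l)$ with $l\geq1$.

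The kernel of $\iota$ in degree $(h,w)$ is a quotient of the reduced homology in degree $(h-1,w-1)$. By descending induction on $l$, the reduced homology also vanishes in the degrees $(h_0-l,w_0-l)$ with $l\ge1$. Thus $b(\omega^{(n+2)})=0$, and $\iota$ is injective in degree $(h_0,w_0)$. In that degree $\pi:\cC_+(FV)\to\cC_+(F)$ is injective too, since the homology of every $E_j$ vanishes there.

So $b(\omega^{(n+1)})=0$ if and only if $b(\zeta)=0$, where $\zeta=\pi\iota\,\omega^{(n+1)}\in\cB_+^{-2,-2n-4}(F)$. By Lemma \ref{lem:corner}, this happens if and only if
$$\partial\zeta=n\,\pi\iota\,\omega^{(n)}=0.$$
It remains to see that $\pi\iota\,\omega^{(n)}\ne0$. By \eqref{eq:BF} we may check this for $V$ in place of $FV$. There $b(\omega^{(n)})\ne0$, by Proposition \ref{prop:omega} and $\vt_c(U)=0$. This class lies in the lowest homological degree of the complex of $\widehat V$, where $\iota$ and $\pi$ are injective. This proves $\vt_c(T_{n,n+1})=f_c(n)$. The statement about $\tau$ holds because $\vt_\tau(T_{n,n+1})=n^2-n\le n^2-1$.
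\end{proof}

\subsection{Twisted Whitehead doubles of twist families}

We return to arbitrary $m$, and put $\delta=q-2h$. All the classes $\omega^{(j)}$ lie on the diagonal $\delta=-1$. Say that an object is \emph{built from} a finite list of objects if it is an iterated extension of members of the list. A homological functor can be nonzero on it in a given bidegree only if it is nonzero on some member in that bidegree. A \emph{diagram} means a tangle with no crossings and no circles; there are finitely many. The next lemma is a variant of Rozansky's estimates \cite{Roz}.

\begin{lemma}\label{lem:est}
For each tangle $W$ there is a constant $C$, independent of $k$ and $\F$, with the following property. The complex $F^kW$ is built from shifted diagrams $D\sh{h,q}$ such that, if $D$ has $2l$ through strands, then
\begin{enumerate}
\item[(a)] $\delta\ge-C$ and $h\ge-2k-2\delta-C$;
\item[(b)] $h\le-2k+C$ if $l\ge1$;
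\item[(c)] $\delta\ge4k-C$ if $l\ge2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write a diagram with $2l$ through strands as $D=v\bar v'$. Then $FD\simeq vF_l\bar v'$ by \eqref{eq:slide}. Expanding $F_l$ and removing circles, we see that $FD$ is built from $D\sh{\mathbf d_l}$ and finitely many shifted diagrams with fewer through strands.

Apply this $k$ times. Each resulting diagram is reached in $k$ steps, at most $m$ of which lower the number of through strands. If it has $2l$ through strands, its shift is therefore $\sum_{i\ge l}k_i\mathbf d_i+O(1)$, with $k_i\ge0$ and $k-m\le\sum k_i\le k$. The shift $\mathbf d_i$ has $h=-2i^2$ and $\delta=2i(i-1)$. Since $2i^2\le2+4i(i-1)$, all the inequalities follow.
\end{proof}

Let $\widetilde\Lambda=\widetilde\Lambda_m$ be the arc algebra for the Frobenius algebra $\F[y][x]/(x^2-y)$ over $\F[y]$, where $y$ has $q$-degree $-4$. It is free over $\F[y]$, and $\widetilde\Lambda/y=\Lambda$. Put
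$$\widetilde B=1_a\widetilde\Lambda1_a=\F[x_1,\dots,x_m]/(x_i^2-x_1^2).$$
For a bounded complex $P$ of finite-dimensional graded $\Lambda$-bimodules, let $\cZ(P)=HH(\widetilde\Lambda;P)$. We stress that this Hochschild homology is taken over $\F$, not over $\F[y]$. Define $\widetilde\cB$ and $\widetilde\cH$ like $\cB$ and $\cH$, using the $\F$-algebras $\widetilde B$ and $\widetilde\Lambda$ and the same coefficients.

The complex of bimodules $\Lambda\otimes^L_{\widetilde\Lambda}\Lambda$ has homology $\Lambda\oplus\Lambda\sh{-1,-4}$, as one sees from the resolution $y:\widetilde\Lambda\to\widetilde\Lambda$ of $\Lambda$. Its truncation gives an exact triangle
$$\Lambda\otimes^L_{\widetilde\Lambda}\Lambda\longrightarrow\Lambda\longrightarrow\Lambda\sh{-2,-4}.$$
The derived tensor product of the first term with $P$, over the enveloping algebra of $\Lambda$, computes $\cZ(P)$. The same holds for $B$, and the inclusion of bar complexes makes the two triangles compatible. We obtain a commutative diagram with exact rows,
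\begin{equation}\label{eq:u}
\begin{array}{ccccc}
\widetilde\cB^{h,q}&\longrightarrow&\cB^{h,q}&\xrightarrow{\ u\ }&\cB^{h+2,q+4}\\
\downarrow&&\downarrow\phi&&\downarrow\phi\\
\widetilde\cH^{h,q}&\longrightarrow&\cH^{h,q}&\xrightarrow{\ u\ }&\cH^{h+2,q+4}.
\end{array}
\end{equation}

\begin{lemma}\label{lem:lift}
In the setting of Proposition \ref{prop:omega}, let $j\ge1$. The class $\omega^{(j)}$ comes from $\widetilde\cB(V)$ if and only if $n=0$ in $\F$.
\end{lemma}

\begin{proof}
Tate's resolution for $\widetilde B$ has the same variables $\xi_i$, and divided power variables $\eta_2,\dots,\eta_m$ with
$$d\eta_i=\varepsilon_i(x_i+x_i')\xi_i-(x_1+x_1')\xi_1.$$
It maps to the resolution for $B$ by $\eta_i\mapsto\varepsilon_i\gamma_i-\gamma_1$. This identifies the complex computing $\widetilde\cB(V)$ with a subcomplex of $N\langle\xi_i,\gamma_i\rangle$ on which $\partial$ vanishes. If $n\ne0$ in $\F$, the class $\partial\omega^{(j)}$ is nonzero, so $\omega^{(j)}$ does not lift. If $n=0$ in $\F$, then $\omega=\sum_{i\ge2}\varepsilon_i\eta_i+\sum_{i<i'}\xi_i\xi_{i'}$ lies in the subcomplex, and so do its divided powers.
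\end{proof}

\begin{lemma}\label{lem:finite}
If $S$ is a one-dimensional graded $\Lambda$-bimodule, then $\cZ(S)$ is finite-dimensional on each diagonal $\delta=\mathrm{const}$.
\end{lemma}

\begin{proof}
By \eqref{eq:slide}, $1_v[F^k]\simeq1_v\Lambda$ as right modules, for every matching $v$. So $[F^k]\otimes_\Lambda S$ has one-dimensional homology, with the same bidegree and idempotents as $S$. It is therefore isomorphic to $S$ in the derived category. Hence, for every $k$, the bimodule $S$ is built from the objects $([D]\otimes_\Lambda S)\sh{h,q}$ given by Lemma \ref{lem:est} with $W=1$.

\medskip
\noindent{\bf Claim.} If $D$ has $2l\le2$ through strands, then $\cZ([D]\otimes_\Lambda S)$ is finite-dimensional.
\medskip

Write $D=v\bar v'$. Let $Q$ be the $(\widetilde\Lambda_m,\widetilde\Lambda_l)$-bimodule of $v$ in the deformed theory; it is finitely generated and projective on either side. Then $[D]\otimes_\Lambda S=Q\otimes_{\widetilde\Lambda_l}P$ for a finite-dimensional bimodule $P$. Cyclic invariance of Hochschild homology gives
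$$HH(\widetilde\Lambda_m;Q\otimes_{\widetilde\Lambda_l}P)\cong HH(\widetilde\Lambda_l;P\otimes_{\widetilde\Lambda_m}Q).$$
The coefficients on the right are finite-dimensional, and $\widetilde\Lambda_0=\F[y]$ and $\widetilde\Lambda_1=\F[x]$ are polynomial rings in one variable. The claim follows.

Next we show that $\delta$ is bounded below on $\cZ(S)$. Fix a homological degree. Each $\cZ([D]\otimes_\Lambda S)$ lies in degrees $h\le0$, so by (b) only diagrams with $l=0$ contribute to the fixed degree when $k$ is large. By the claim and (a), their contributions satisfy a lower bound on $\delta$ independent of $k$, and hence of the chosen degree. Every finite-dimensional graded bimodule is built from one-dimensional ones. So $\delta$ is also bounded below on each $\cZ([D]\otimes_\Lambda S)$.

Finally, fix a diagonal. By (c) and this lower bound, diagrams with $l\ge2$ do not contribute to it when $k$ is large. The remaining contributions are finite-dimensional by the claim.
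\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:twist}]
Cut $K$ open along the disk. Form $V$ as in Proposition \ref{prop:omega}, with a framing $t$ such that $t\ge\vt_c(K)$ for all $c$. Consider the classes $\omega^{(j)}\in\cB(F^kV)$. We know that
\begin{equation}\label{eq:test}
b(\omega^{(j)})=0\quad\Longleftrightarrow\quad\vt_c(K_k)>t+kn^2-j.
\end{equation}
In particular $b(1)\ne0$, by \eqref{eq:adj}.

Suppose first that $n\ne0$ in $\F$. All constants in this case are independent of $k$ and $c$. Each $\cC(D)$ lies in degree $h=0$ and in a bounded range of $q$-degrees. By Lemma \ref{lem:est}(a), $\cC(F^kV)$ vanishes on the diagonal $\delta=-1$ in degrees $h\le-2k-C_1$. So \eqref{eq:test} gives $\vt_c(K_k)\ge k(n^2-1)-O(1)$.

For the upper bound, Lemma \ref{lem:lift} and \eqref{eq:u} show that $u\omega^{(j)}$ is a nonzero multiple of $\omega^{(j-1)}$. Therefore $u^j\phi(\omega^{(j)})$ is a nonzero multiple of $\phi(1)$, and $\phi(\omega^{(j)})\ne0$ for all $j$.

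If $D=v\bar v'$ has no through strands, then $x_*[D]=x_*\Lambda1_v\otimes1_{v'}\Lambda$ up to a $q$-shift. Its Hochschild homology is $1_{v'}x_*\Lambda1_v$, and $\psi$ is an isomorphism. For any other diagram, the cone of $\psi$ lies in degrees $h\le0$. By Lemma \ref{lem:est}(b), $\psi$ is thus injective on $\cH(F^kV)$ in degrees $h\ge-2k+C_2$. Hence $b(\omega^{(j)})\ne0$ for $j\le k-C_2/2$. Together with \eqref{eq:adj}, this gives $\vt_c(K_k)\le k(n^2-1)+O(1)$.

Now suppose that $n=0$ in $\F$. There are only finitely many such $c$, so constants may depend on $c$. By \eqref{eq:slide}, the homology of $x_*[F^kV]$ is independent of $k$ as a bigraded vector space. So $x_*[F^kV]$ is built from one-dimensional bimodules whose bidegrees lie in a fixed finite set. By Lemma \ref{lem:finite}, there is a $j\ge1$ such that $\widetilde\cH^{-2j,-4j-1}(F^kV)=0$ for all $k$. By Lemma \ref{lem:lift} and \eqref{eq:u}, $\phi(\omega^{(j)})$ comes from this group, so $b(\omega^{(j)})=0$. Thus $t+kn^2-j<\vt_c(K_k)\le t+kn^2$.
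\end{proof}

\subsection{Knots with prescribed $\tau$ and $s$}

Let $\nu$ be $\tau$ or $s_c/2$, and write $\vt=\vt_\nu$. In either case $\vt(J)+\vt(-J)\ge0$, by Hedden's formula or Lemma \ref{lem:mirror}. For inequalities related to the next lemma, see Park \cite{Park}.

\begin{lemma}\label{lem:tie}
Let the knot $K'$ be obtained from $K$ by tying a pair of oppositely oriented parallel strands into the knot $J$ with framing $t$. Then $\nu(K')\ge\nu(K)$ if $t<\vt(J)$, and $\nu(K')\le\nu(K)$ if $t>\vt(J)$. Consequently,
$$|\vt(J\#J')-\vt(J)-\vt(J')|\le1,\qquad|\vt(J)+\vt(-J)|\le1.$$
\end{lemma}

\begin{proof}
One oriented saddle turns $K'$ into $K\#L(J,t)$, and a second turns this into $K\#D_+(J,t)$. This cobordism has genus one, so $\nu(K')\ge\nu(K)+\nu(D_+(J,t))-1$. That is the first inequality. If $t>\vt(J)$, then $-t<\vt(-J)$, and the second follows by mirroring.

Now tie $J$ with framing $\vt(J)-1$ into $D_+(J',\vt(J')-1)$, and with framing $\vt(J)+1$ into $D_+(J',\vt(J'))$. This gives the two bounds on $\vt(J\#J')$. The last inequality follows because $\vt$ vanishes on the slice knot $J\#-J$.
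\end{proof}

Let $P(J,t;J',t')$ be the boundary of the plumbing of two annuli, with cores $J,J'$ and framings $t,t'$. Thus $P(U,-1;J,t)=D_+(J,t)$. The knot $P(J,0;J',0)$ has genus at most one and Alexander polynomial one. Levine \cite{Lev} computed $\tau$ for these knots, and we need a partial version of his formula for every $\nu$.

\begin{lemma}\label{lem:plumb}
If $|\vt(J)|\ge2$ and $|\vt(J')|\ge2$, then
$$\nu(P(J,0;J',0))=\tfrac12\big(\operatorname{sign}\vt(J)+\operatorname{sign}\vt(J')\big).$$
\end{lemma}

\begin{proof}
If both signs are positive, tie $J$ and $J'$, each with framing $1$, into the bands of the right-handed trefoil $P(U,-1;U,-1)$. Lemma \ref{lem:tie} and the genus bound give $\nu=1$. If both are negative, start from the left-handed trefoil and use framing $-1$. If $\vt(J)>0>\vt(J')$, then
$$0\le\nu(P(U,-1;J',0))\le\nu(P(J,0;J',0))\le\nu(P(J,0;U,1))\le0.$$
The outer inequalities hold because the first knot is a positive Whitehead double and the last is the mirror of one.
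\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:geo}]
The conditions are necessary by the slice genus bounds and item (3) of the introduction. For sufficiency, let $I=\{\tau,0,2,3,5,\dots\}$. Let $\mathcal V$ be the space of functions $a:I\to\Q$ with $a_p=a_0$ for all but finitely many primes $p$. It has a basis consisting of the indicator functions $\chi_\tau$ and $\chi_p$, for $p$ prime, and the indicator function $\mathbf1$ of $I\setminus\{\tau\}$.

Fix $n\ge2$. By Theorem \ref{thm:twist} and $\vt_\tau=2\tau$, we have $\vt_i(T_{n,kn+1})=k\,A^n_i+O(1)$ uniformly in $i\in I$ and $k$, where
$$A^n=(n^2-n)\chi_\tau+(n^2-1)\mathbf1+\sum_{p\mid n}\chi_p.$$
The vectors $A^4-A^2=10\chi_\tau+12\cdot\mathbf1$ and $A^8-A^2=54\chi_\tau+60\cdot\mathbf1$ are independent. So the span of the $A^n$ contains $\chi_\tau$ and $\mathbf1$. Using $A^p$, it also contains each $\chi_p$, and hence it is all of $\mathcal V$.

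Let $\sigma\in\mathcal V$ take values $\pm1$. Write $r\sigma=\sum_nr_nA^n$, a finite sum, with integers $r>0$ and $r_n$. Let $J$ be the connected sum of $r_n$ copies of $T_{n,kn+1}$ for each $n$, where a negative $r_n$ means copies of the inverse. Lemma \ref{lem:tie} gives $\vt_i(J)=kr\sigma_i+O(1)$, uniformly in $i$. For large $k$ we obtain a knot $J_\sigma$ with $\sigma_i\vt_i(J_\sigma)\ge2$ for all $i\in I$.

Any $a\in\mathcal V$ with values in $\{-1,0,1\}$ is the average of two such functions $\sigma$ and $\sigma'$. By Lemma \ref{lem:plumb}, it is realized by $P(J_\sigma,0;J_{\sigma'},0)$. Finally, an integer-valued $a\in\mathcal V$ with all $|a_i|\le g$ is a sum of $g$ elements of $\mathcal V$ with values in $\{-1,0,1\}$. The connected sum of the corresponding knots realizes $a$, has Seifert genus at most $g$, and has Alexander polynomial one.
\end{proof}

\begin{thebibliography}{99}
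\bibitem{BN} D. Bar-Natan, \emph{Khovanov's homology for tangles and cobordisms}, Geom. Topol. 9 (2005), 1443--1499.
\bibitem{FQ} M. Freedman and F. Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.
\bibitem{He} M. Hedden, \emph{Knot Floer homology of Whitehead doubles}, Geom. Topol. 11 (2007), 2277--2338.
\bibitem{HO} M. Hedden and P. Ording, \emph{The Ozsv\'ath-Szab\'o and Rasmussen concordance invariants are not equal}, Amer. J. Math. 130 (2008), 441--453.
\bibitem{Kh} M. Khovanov, \emph{A functor-valued invariant of tangles}, Algebr. Geom. Topol. 2 (2002), 665--741.
\bibitem{KWZ} A. Kotelskiy, L. Watson and C. Zibrowius, \emph{Immersed curves in Khovanov homology}, arXiv:1910.14584.
\bibitem{Lev} A. S. Levine, \emph{Knot doubling operators and bordered Heegaard Floer homology}, J. Topol. 5 (2012), 651--712.
\bibitem{LZ} L. Lewark and C. Zibrowius, \emph{Rasmussen invariants of Whitehead doubles and other satellites}, J. Reine Angew. Math. 816 (2024), 241--296.
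\bibitem{LS} R. Lipshitz and S. Sarkar, \emph{A refinement of Rasmussen's $s$-invariant}, Duke Math. J. 163 (2014), 923--952.
\bibitem{Liv} C. Livingston, \emph{Slice knots with distinct Ozsv\'ath-Szab\'o and Rasmussen invariants}, Proc. Amer. Math. Soc. 136 (2008), 347--349.
\bibitem{LN} C. Livingston and S. Naik, \emph{Ozsv\'ath-Szab\'o and Rasmussen invariants of doubled knots}, Algebr. Geom. Topol. 6 (2006), 651--657.
\bibitem{MTV} M. Mackaay, P. Turner and P. Vaz, \emph{A remark on Rasmussen's invariant of knots}, J. Knot Theory Ramifications 16 (2007), 333--344.
\bibitem{MMSW} C. Manolescu, M. Marengon, S. Sarkar and M. Willis, \emph{A generalization of Rasmussen's invariant, with applications to surfaces in some four-manifolds}, Duke Math. J. 172 (2023), 231--311.
\bibitem{OS} P. Ozsv\'ath and Z. Szab\'o, \emph{Knot Floer homology and the four-ball genus}, Geom. Topol. 7 (2003), 615--639.
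\bibitem{Park} J. Park, \emph{Inequality on $t_\nu(K)$ defined by Livingston and Naik and its applications}, arXiv:1603.04740.
\bibitem{Ras} J. Rasmussen, \emph{Khovanov homology and the slice genus}, Invent. Math. 182 (2010), 419--447.
\bibitem{Ren} Q. Ren, \emph{Lee filtration structure of torus links}, arXiv:2305.16089.
\bibitem{Roz} L. Rozansky, \emph{A categorification of the stable $SU(2)$ Witten-Reshetikhin-Turaev invariant of links in $S^2\times S^1$}, arXiv:1011.1958.
\bibitem{Sch} D. Sch\"utz, \emph{On an integral version of the Rasmussen invariant}, arXiv:2202.00445.
\bibitem{Sto} M. Sto\v si\'c, \emph{Khovanov homology of torus links}, Topology Appl. 156 (2009), 533--541.
\bibitem{Tate} J. Tate, \emph{Homology of Noetherian rings and local rings}, Illinois J. Math. 1 (1957), 14--27.
\bibitem{Wil} M. Willis, \emph{Khovanov homology for links in $\#^r(S^2\times S^1)$}, Michigan Math. J. 70 (2021), 675--748.
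\end{thebibliography}

\end{document}
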